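# Computing Approximately Revenue-Optimal Auctions for Subadditive Bidders in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider revenue maximization with $n$ bidders whose valuations are subadditive over $m$ independent items. Cai, Oikonomou and Zhao (2022) computed a constant approximation for XOS bidders, using an oracle stronger than demand queries, and asked for an algorithm for subadditive bidders. We give one. In expected polynomial time, with only value and demand queries, it computes a sequential mechanism with posted bundle prices that earns a constant fraction of the optimal Bayesian revenue.

If only item prices and entry fees are allowed, so that the bidders' choices can also be computed by demand queries, we obtain a ratio of $O(\log\log m)$ for subadditive bidders and $O(1)$ for XOS bidders. All results allow private budgets that are independent of the valuations. The analysis treats an entry fee as a budget chosen by the seller, and resembles the way Fotakis, Lotidis and Podimata (2019) analyze posted prices for liquid welfare.

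## 1 Introduction

Suppose that an airport hires you to sell next season's landing slots. You have good statistics on what each airline thinks of each slot. You also know that no airline values a package above the sum of its parts. The literature assures you that a fairly simple auction earns a constant fraction of the best possible revenue.

The airport then asks for the actual prices, and here the literature is less helpful. The known proofs start from an optimal auction, or from an equilibrium of a Bayesian game. Either object has an entry for every possible type of every airline, and there are exponentially many types. This paper shows how to find good prices without them.

**Problem Definition.** A set $U=\{1,\dots,m\}$ of items is sold to $n$ bidders. Bidder $i$ has a private type $t_i=(t_{ij})_{j\in U}$ and a private budget $B_i\ge0$. All the variables $t_{ij}$ and $B_i$ are independent, with explicitly given distributions of finite support.

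Her value $v_i(t_i,S)$ for a bundle $S$ depends only on $(t_{ij})_{j\in S}$. It is monotone in $S$, zero on $\emptyset$, and *subadditive*:
$$v_i(t_i,S\cup T)\le v_i(t_i,S)+v_i(t_i,T).$$
A valuation is *XOS* if it is a maximum of nonnegative additive functions.

For any given type, a *value query* returns $v_i(t_i,S)$. A *demand query* at item prices $p\ge0$ returns a bundle maximizing $v_i(t_i,S)-p(S)$, where $p(S)=\sum_{j\in S}p_j$. *Polynomial time* means expected time polynomial in $n$, $m$, the support sizes of the $t_{ij}$ and $B_i$, and the bit length of values, budgets and probabilities. Each query takes one step.

We want to compute, in polynomial time, a mechanism whose expected revenue approximates the optimal Bayesian incentive compatible revenue $\mathrm{OPT}$. The standard problem is the special case in which budgets never bind.

### 1.1 Previous Work on Revenue

The results in this subsection assume no budgets. Simple mechanisms give constant approximations for unit-demand bidders [CHMS10], additive bidders [BILW14, Yao15, CDW16], one subadditive bidder [RW15], and matroid-constrained bidders [CM16].

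Cai and Zhao [CZ17] studied two sequential formats. Under *rationed posted prices*, each bidder may buy one item. Under a *two-part tariff*, she pays an entry fee and then buys at anonymous item prices. The better of the two is $O(1)$-approximate for XOS bidders and $O(\log m)$-approximate for subadditive bidders. Dütting, Kesselheim and Lucier [DKL20] improved the latter ratio to $O(\log\log m)$. Cai, Chen and Wu [CCW23] obtained a constant at Bayes–Nash equilibria of modified simultaneous auctions. For general bidders, these revenue guarantees are existential.

The closest work is by Cai, Oikonomou and Zhao [COZ22], who compute a constant approximation for XOS bidders. Their algorithm uses an *adjustable demand oracle*, which they show cannot be simulated efficiently by value, demand and XOS queries. They leave the extension to subadditive bidders as an open problem. We know of no earlier algorithm that resolves it.

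For welfare, Correa and Cristi [CC23] proved a constant-factor prophet inequality for subadditive bidders. MacRury et al. [MNP+26] recently made it efficient, and the ratio has since been improved [Eff26]. These are allocation algorithms and give no revenue guarantee.

### 1.2 Intuition, Main Ideas, and Contribution

Our analysis parallels an idea of Fotakis, Lotidis and Podimata [FLP19]. They analyze posted prices through the *liquid* valuation $\min\{v,B\}$, which remains XOS or subadditive if $v$ is. A real bidder does not optimize this capped function. Their Lemma 3.3 shows that this does little harm: the liquid value of her actual choice covers both its price and the liquid utility of every other bundle.

A similar statement holds for payments, with a cap chosen by the seller. Suppose that each bundle is sold at its cost to the seller plus a fee $f$. The bidder's payment covers the cost of whatever she takes. It is also at least $\min\{B,f\}$ whenever *some* bundle is worth its price (Lemma 3.2). Revenue therefore behaves like liquid welfare with budgets $\min\{B,f\}$.

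The computational gain is that the seller need not predict which bundle a bidder will take. It is enough to have an efficient online algorithm for the capped welfare, with no incentive properties. We define the cost of a bundle as the loss that its removal causes to this algorithm, and estimate the loss by simulation.

It remains to choose the caps and compare the result with $\mathrm{OPT}$. We split each optimal payment into a part due to one item and a part that survives the removal of any one item. Selling single items recovers the first part. The second part has a light tail, so a fee recovers it.

**Contribution.** We prove the following, using only value and demand queries.

1. For subadditive bidders, an $O(1)$-approximate sequential posted-price mechanism can be computed in polynomial time (Theorem 6.1).
2. In the two formats of [CZ17, COZ22], one can compute an $O(\log\log m)$-approximation for subadditive bidders and an $O(1)$-approximation for XOS bidders (Theorem 5.1). This makes the revenue bound of [DKL20] constructive and removes the adjustable oracle from [COZ22].

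In the second result, the whole direct mechanism runs in polynomial time. In the first, the seller runs in polynomial time and each bidder chooses for herself from a menu with non-additive prices. We do not claim that demand queries can find her exact favorite. However, the revenue guarantee only requires her to consider one suggested bundle, which a single demand query finds (Remark 6.5). We have not optimized the constants, which are large.

Several tools come from earlier work:

- Separating out one item follows [BILW14, RW15, CDW16], and the tail bound is the first-passage argument of Hoffmann-Jørgensen [HJ74].
- Fees obtained from samples appear in [GK16, CD17].
- Our price search is a multiplicative update in the spirit of [KV12].
- The repeated squaring in Section 5 is from [DKL20].
- The rounding in Lemma 6.2 is due to [CC23, MNP+26].
- Banihashem et al. [BHK+24] convert online algorithms into posted prices for the welfare objective.

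### 1.3 Previous Work on Budgets

Liquid welfare was defined by Dobzinski and Paes Leme [DPL14]. For revenue, Che and Gale [CG00] showed that a private budget calls for nonlinear prices even with one item. Constant approximations for additive bidders are known when the type space is listed explicitly [BGGM10, DDW15], or under hazard rate assumptions [BGGM10].

Cheng et al. [CGMW18] treat one additive bidder with independent items, whose budget is public or has a monotone hazard rate. They also show that simple mechanisms fail when the budget may depend on the values. We keep their independence assumption and allow any budget distribution of finite support.

## 2 Notation and Preliminaries

Write $[j]=\{1,\dots,j\}$ and $V_{ij}=v_i(t_i,\{j\})$. Let $V_{\max}$ be the largest possible $V_{ij}$. A bidder without a budget is modelled by $B_i=mV_{\max}$. When the bidder or her type is clear, we drop it from the notation.

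The *liquid value of a fee* $f\ge0$ is
$$g_i(f)=\mathbb E[\min\{B_i,f\}].$$
This function is nondecreasing and concave. It satisfies $g_i(f)\le f$, and $g_i(af)\le a\,g_i(f)$ for $a\ge1$.

**Definition 2.1 (Benchmark).** $\mathrm{OPT}$ is the largest expected revenue of a randomized direct mechanism with the following properties. For each bidder with type $t$ and budget $b$, in expectation over the other bidders and the mechanism's coins:

- her payment is at most $b$;
- her utility, which is value minus payment, is nonnegative;
- she gains nothing by reporting any $(t',b')$ with $b'\le b$.

Without budgets, this is the usual optimal Bayesian revenue. Enforcing budgets ex post, or guarding against overstated budgets, can only lower it.

A *menu* is a set of lotteries over bundles. Each has a price, paid before the lottery is drawn, and the empty bundle is free. A bidder takes an affordable lottery of maximum expected utility, breaking ties toward the larger payment. We use two kinds of menu.

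**Definition 2.2 (Fee menu).** A fee menu consists of a set $A$ of available items, a fee $f\ge0$, and costs $c(S)\ge0$ with $c(\emptyset)=0$. A nonempty bundle $S\subseteq A$ has price $f+c(S)$. Any lottery over bundles may be bought at its expected price.

**Definition 2.3 (Item menu).** A *tariff* for an item is a finitely supported measure $\mu$ on positive numbers, of total mass at most one. It offers $\mu(r)$ units of winning probability at price $r$ per unit. An item menu has a tariff for each available item, and the bidder may buy from at most one of them.

Facing the tariff $\mu$ alone, a bidder with value $V$ spends
$$\min\{B,P_\mu(V)\},\qquad\text{where }P_\mu(V)=\sum_{r\le V}r\,\mu(r).$$
We call this her *standalone purchase*.

Finally, let $L=\max_{i,j,r}g_i(r)\Pr[V_{ij}\ge r]$, where $r$ ranges over the support of $V_{ij}$. A single tariff earns $L$, so $L\le\mathrm{OPT}$. If $L=0$, every bidder surely has zero budget or surely has zero values, and $\mathrm{OPT}=0$. We therefore assume $L>0$.

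## 3 Approach

All our mechanisms have the form of Algorithm 1. The order of the bidders is arbitrary but fixed in advance.

> **Algorithm 1: Core Mechanism**
> 1. Set $A_1=U$.
> 2. For $i=1,\dots,n$, post a menu on $A_i$ that does not depend on the reports of bidders $i,\dots,n$. Charge bidder $i$ for her chosen lottery, draw her bundle, and remove it from $A_i$ to obtain $A_{i+1}$.

**Lemma 3.1 (Truthfulness).** In Algorithm 1, choosing according to one's true type and budget is a dominant strategy. Budgets are never exceeded and expected utilities are nonnegative. The choice from an item menu, or from a fee menu with additive costs, can be computed in polynomial time. Without budgets, the choice from any fee menu can be taken to be a single bundle.

The proof is in Appendix A. The next lemma is our counterpart, for payments, of [FLP19, Lemma 3.3].

**Lemma 3.2.** Consider a bidder facing a fee menu.

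1. Her payment is at least the expected cost of the bundle she receives.
2. If some nonempty $T\subseteq A$ has $v(T)\ge f+c(T)$, her payment is at least $\min\{B,f\}$.

*Proof.* The first claim holds because $f\ge0$. For the second, suppose that she pays less than $\min\{B,f\}$. Then she has money left, and her lottery puts positive mass on $\emptyset$. Moving a little of this mass to $T$ raises her payment without lowering her utility. This contradicts her choice. ∎

**Searching for prices.** A *demand simulator* is a polynomial-time procedure that maps item prices $p$ to a random set $D(p)\subseteq U$, such that $j\notin D(p)$ whenever $p_j>V_{\max}$.

> **Algorithm 2: Price Search**, for a simulator $D$ and a rational $\eta\in(0,1/2]$
> 1. Let $\zeta=L/(200m)$, $\gamma=\eta/4$ and $N=\lceil(2/\eta)\log_2(2V_{\max}/\zeta)\rceil$. Set $p^1_j=\zeta$ for all $j$.
> 2. For $s=1,\dots,N$, draw $D^s\sim D(p^s)$. Obtain $p^{s+1}$ by doubling the prices in $D^s$ and multiplying the others by $1-\gamma$.
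> 3. Output $p^s$ for a uniformly random $s\in[N]$.

**Lemma 3.3.** Let $p$ be the output of Algorithm 2, and let $D$ be a fresh draw of $D(p)$. Over the randomness of both,
$$\Pr[j\in D]\le\eta\quad\text{for all }j,\qquad \mathbb E[p(U)]\le\frac5\eta\,\mathbb E[p(D)]+\frac{\mathrm{OPT}}{100}.$$
The running time is polynomial if $1/\eta$ is a polynomially bounded integer.

*Proof.* The pair $(p,D)$ is distributed as $(p^s,D^s)$ for a uniform $s$. No price ever exceeds $2V_{\max}$. So if $j$ lies in $k$ of the sets $D^s$, then $\zeta2^k(1-\gamma)^N\le2V_{\max}$. Since $1-\gamma\ge2^{-2\gamma}$,
$$k\le2\gamma N+\log_2(2V_{\max}/\zeta)\le\eta N.$$
This gives the first inequality.

For the second, sum the identity $p^{s+1}(U)=(1-\gamma)p^s(U)+(1+\gamma)p^s(D^s)$ over $s$ to get
$$\gamma\sum_sp^s(U)\le m\zeta+(1+\gamma)\sum_sp^s(D^s).$$
Divide by $\gamma N\ge1/2$, and use $(1+\gamma)/\gamma\le5/\eta$ and $2m\zeta\le\mathrm{OPT}/100$. Both $N$ and the bit length of the prices are polynomial. ∎

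**Splitting the optimal revenue.** Fix an optimal mechanism, for the analysis only. Consider a bidder with type $t$ and budget $b$. Let $S^*$ be her random bundle in this mechanism and $q$ her expected payment. Put
$$x_j=\Pr[j\in S^*],\qquad w(T)=\mathbb E[v(t,S^*\cap T)].$$
The function $w$ is monotone and subadditive, and it is XOS if $v(t,\cdot)$ is. Feasibility gives $\sum_i\mathbb E[x_{ij}]\le1$ for every $j$.

Let $j^*$ minimize $w(U\setminus\{j\})$. With $q^+=\max\{q,0\}$, define
$$h=\min\{q^+/2,\ w(U\setminus\{j^*\})\},\qquad y=q^+-2h\ge0.$$
Then
$$h\le b,\qquad h\le w(U\setminus\{j\})\quad\text{for every }j.\tag{1}$$
Setting $Y=\sum_i\mathbb E[y_i]$ and $H=\sum_i\mathbb E[h_i]$, we have
$$\mathrm{OPT}\le Y+2H.\tag{2}$$
Section 4 recovers $Y$. Sections 5 and 6 recover $H$ in two different ways.

**Choosing a fee.** Fix a bidder, item prices $p$ and an available set $A$. Her *surplus* on $T$ is
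$$u(T)=\max_{S\subseteq T\cap A}\{v(t,S)-p(S)\}.$$
It is monotone and subadditive in $T$, and depends only on $(t_j)_{j\in T}$. Averaging over $S^*$ gives
$$w(T)\le u(T)+\sum_{j\in T}p_jx_j\qquad\text{for }T\subseteq A.\tag{3}$$
Define
$$Z=\min_ju(U\setminus\{j\}),\qquad \delta(f)=\Pr[u(U)\ge f],\qquad \Pi=\sup_{f>0}g(f)\delta(f).$$
By Lemma 3.2, a fee menu offered to this bidder alone earns at least $g(f)\delta(f)$. Hence $\Pi\le\mathrm{OPT}$.

**Lemma 3.4.** For all $f>0$, $\Pr[Z\ge2f]\le\delta(f)^2$. Moreover, $\mathbb E[\min\{B,Z\}]\le4\Pi$.

*Proof.* Suppose that $Z\ge2f$, and let $j$ be the first index with $u([j])\ge f$. By subadditivity,
$$u(U\setminus[j])\ge Z-u([j-1])>f.$$
The event that $j$ is the first such index depends only on $t_1,\dots,t_j$. The event $u(U\setminus[j])>f$ is independent of it and has probability at most $\delta(f)$. Summing over $j$ proves the first claim.

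Now let $X\ge0$ be any random variable with $\Pr[X\ge f]\le\delta(f)^2$ for all $f>0$. Substituting $r=g(f)$,
$$\mathbb E[g(X)]\le\int_0^\infty\delta(f)^2g'(f)\,df\le\int_0^\infty\min\{1,\Pi^2/r^2\}\,dr=2\Pi.\tag{4}$$
Since $B$ is independent of $Z$, we get $\mathbb E[\min\{B,Z\}]=\mathbb E[g(Z)]\le2\,\mathbb E[g(Z/2)]\le4\Pi$. ∎

The best fee may be accepted with exponentially small probability, so sampling alone cannot find it. Our *fee rule* tosses a fair coin between two options. Each returns a fee $f$ and an event $C$ about the bidder's type.

- **Option 1.** Choose $f>0$ to maximize $g(f)\Pr[\max_ju(\{j\})\ge f]$, and let $C$ be the event $\max_ju(\{j\})\ge f$. If no $u(\{j\})$ can be positive, return $f=0$ and the sure event.
- **Option 2.** Draw two fresh types and let $f$ be the smaller of their surpluses $u(U)$. Let $C$ be the sure event.

In Option 1, it suffices to try the possible values of $V_j-p_j$, and independence lets us compute the probabilities exactly. We can also sample a type conditioned on $C$, by first drawing the least index $j$ with $u(\{j\})\ge f$. All of this takes polynomial time.

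Call a type *qualified* if it lies in $C$ and has $u(U)\ge f>0$.

**Lemma 3.5.** Over the fee rule and an independent type $t$,
$$\mathbb E\big[g(f)\,\mathbf 1[t\text{ is qualified}]\big]\ge\frac{\Pi}{2000},\qquad \mathbb E\big[g(f)\Pr\nolimits_t[C]\big]\le2\,\mathrm{OPT}.$$

*Proof.* Let $\Pi_1\le\Pi$ be the maximum in Option 1. Let $f_0\ge0$ be the largest number with $\delta(f_0)\ge1/6$. Since $u(U)\le Z+\max_ju(\{j\})$, Lemma 3.4 gives
$$\delta(3f)\le\delta(f)^2+\Pr[\max_ju(\{j\})\ge f].$$
For $f>f_0$, this implies $g(3f)\delta(3f)\le\Pi/2+3\Pi_1$. For $f\le f_0$, we have $g(3f)\delta(3f)\le3g(f_0)$. Therefore
$$\Pi\le\max\{6\Pi_1,\ 3g(f_0)\}.$$

Under Option 1, the first expectation in the lemma equals $\Pi_1$. Under Option 2, consider the surpluses of $t$ and of the two samples. With probability at least $(1/6)^3\cdot(2/3)=1/324$, all three are at least $f_0$ and that of $t$ is not the unique smallest. The expectation is then at least $g(f_0)/324$. Averaging the two options gives at least $\Pi/1944$.

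The second expectation is $\Pi_1$ under Option 1. Under Option 2 it is at most $2\Pi$, by (4). ∎

## 4 Selling Single Items

Fix a bidder. For a positive $\beta$ in the support of $V_j$, let
$$R_j(\beta)=\max_\mu\ \mathbb E[\min\{B,P_\mu(V_j)\}],$$
where $\mu$ ranges over tariffs whose unit prices are all at least the *floor* $\beta$. Rounding unit prices up to the support of $V_j$, and discarding those above it, loses nothing. So $R_j(\beta)$ is the value of a linear program of polynomial size. Without budgets the objective is linear in $\mu$, and we take the optimal tariff to be a single posted price.

Given item prices $p$, consider the following linear program. It has a variable $a_{j\beta}\ge0$ for each floor $\beta\ge p_j$.
$$I(p)=\max\Big\{\sum_{j,\beta}a_{j\beta}R_j(\beta)\ :\ \sum_\beta a_{j\beta}\le1\ \ \forall j,\quad\sum_{j,\beta}a_{j\beta}\Pr[V_j\ge\beta]\le\frac12\Big\}.$$
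An optimal solution defines a random item menu. Independently for each $j$, use the optimal tariff with floor $\beta$ with probability $a_{j\beta}$. With the remaining probability, do not offer $j$.

> **Algorithm 3: Item Mechanism**
> 1. Define $D(p)$ as follows. Pick a uniformly random bidder and draw her menu at $p$, her type and her budget. Include each item with the winning probability of her standalone purchase.
> 2. For each bidder $i$, run Algorithm 2 independently with $\eta=1/(2n)$, and draw her menu at the resulting prices.
> 3. Run Algorithm 1 with these menus, restricted to the available items.

**Theorem 4.1.** Algorithm 3 runs in polynomial time, and its expected revenue $\mathrm{Rev}_{\rm item}$ satisfies
$$Y\le64\,\mathrm{Rev}_{\rm item}+\mathrm{OPT}/100.$$

To prove the theorem, we extract tariffs from the optimal mechanism. Let a bidder randomize between staying out and making reports $(t',b')$ with $b'\le b$. Let $\varphi_{j,b}(z)$ be the largest probability of receiving $j$ that she can obtain in this way, if the average of $q^+$ over her reports is at most $z$.

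The function $\varphi_{j,b}$ takes values in $[0,1]$. It is piecewise linear, concave and nondecreasing in $z\ge0$, and nondecreasing in $b$. Write $\varphi'_{j,b}$ for its right derivative, and let $\lambda_{j,b}(V)$ be the length of the set
$$\{z\in[0,b):\ 2V\varphi'_{j,b}(z)\ge1\}.$$
Since $\varphi'_{j,b}$ has integral at most one, $\lambda_{j,b}(V)\le\min\{b,2V\}$.

**Lemma 4.2.** For every type and budget, $y\le V_{j^*}x_{j^*}$ and $y\le\lambda_{j^*,b}(V_{j^*})$.

*Proof.* We may assume $y>0$, so that $h=w(U\setminus\{j^*\})$ and $q=y+2h$. Write $V$, $x$ and $\varphi$ for $V_{j^*}$, $x_{j^*}$ and $\varphi_{j^*,b}$.

By subadditivity, the bidder's truthful utility is at most $Vx+h-q$. By monotonicity, the deviation defining $\varphi(z)$ gives her at least $V\varphi(z)-z$. Hence
$$V\varphi(z)-z\le Vx+h-q\qquad\text{for all }z\ge0.$$
Taking $z=0$ gives $Vx\ge q-h\ge y$.

Now let $z<y$. Her truthful report shows that $x\le\varphi(q)$, and concavity gives $\varphi(q)\le\varphi(z)+(q-z)\varphi'(z)$. Therefore
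$$V\varphi'(z)(q-z)\ge q-z-h\ge(q-z)/2,$$
where the last step uses $2h=q-y$. So $2V\varphi'(z)\ge1$ on $[0,y)$. Since $y\le q\le b$, the claim follows. ∎

The curves $\varphi_{j,b}$ depend on the budget, which the seller does not know. The next lemma joins pieces of them into one tariff.

**Lemma 4.3.** For every floor $\beta$,
$$R_j(\beta)\ge\tfrac12\,\mathbb E\big[\lambda_{j,B}(V_j)\,\mathbf 1[V_j\ge\beta]\big].$$

*Proof.* Draw independent copies of $B$ until the largest possible budget appears. Let $b_1<\dots<b_r$ be the successive record values, and put $b_0=0$. For $z\in[b_{k-1},b_k)$, let $b(z)=b_k$. This is the first draw that exceeds $z$, so it is distributed as $B$ conditioned on $B>z$.

Let $s(z)=\varphi'_{j,b(z)}(z)$. For each $z\in[0,b_r)$ with $s(z)>0$, offer $s(z)\,dz$ units of probability at unit price $\max\{\beta,1/(2s(z))\}$. The total mass is
$$\sum_{k=1}^r\big(\varphi_{j,b_k}(b_k)-\varphi_{j,b_k}(b_{k-1})\big)\le1,$$
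because $\varphi_{j,b_k}(b_{k-1})\ge\varphi_{j,b_{k-1}}(b_{k-1})$ for $k\ge2$. We have thus defined a random tariff $\mu$.

Fix a value $V\ge\beta$. Each $z$ with $2Vs(z)\ge1$ has unit price at most $V$ and contributes at least $dz/2$ to $P_\mu(V)$. Hence
$$\min\{B,P_\mu(V)\}\ge\frac12\int_0^B\mathbf 1[2Vs(z)\ge1]\,dz.$$
The real budget is independent of the draws. So the right side has expectation
$$\frac12\int_0^{b_r}\Pr[B>z]\,\Pr\big[2V\varphi'_{j,B}(z)\ge1\ \big|\ B>z\big]\,dz=\frac12\,\mathbb E[\lambda_{j,B}(V)].$$
Now average over $V_j$, which is independent of $B$. Some realization of $\mu$ is at least as good as the average. ∎

**Lemma 4.4.** For each bidder and all prices $p$, $\ \mathbb E[y]\le\sum_jp_j\,\mathbb E[x_j]+6I(p)$.

*Proof.* Let $V'_j=V_j\mathbf 1[V_j\ge p_j]$. Let $\tau\ge0$ be the smallest number with $\sum_j\Pr[V'_j>\tau]\le1/2$. Apply the first bound of Lemma 4.2 if $V_{j^*}<p_{j^*}$, and the second bound otherwise. This gives
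$$y\le\sum_jp_jx_j+\min\{b,2\tau\}+\sum_j\lambda_{j,b}(V_j)\,\mathbf 1[V'_j>\tau].$$

We bound the last two terms by two feasible solutions of the program for $I(p)$. In each, items with no suitable floor are omitted.

First, give each $j$ the least floor that is at least $p_j$ and exceeds $\tau$, with $a_{j\beta}=1$. This is feasible by the choice of $\tau$. By Lemma 4.3, the last term has expectation at most $2I(p)$.

Second, if $\tau>0$, then $\sum_j\Pr[V'_j\ge\tau]>1/2$. Give each $j$ the least floor $\beta\ge\max\{p_j,\tau\}$, with a common value of $a_{j\beta}$ that makes the last constraint tight. Since $R_j(\beta)\ge g(\tau)\Pr[V_j\ge\beta]$, we get $I(p)\ge g(\tau)/2$. So the middle term has expectation at most $2g(\tau)\le4I(p)$. ∎

*Proof of Theorem 4.1.* An item with $p_j>V_{\max}$ has no admissible floor, so $D$ is a demand simulator. Let $p$ be the output of Algorithm 2, and put $\bar I=\sum_i\mathbb E[I_i(p)]$.

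Every unit of item $j$ costs at least $p_j$, so $\mathbb E[p(D)]\le\bar I/n$. Lemma 3.3 gives $\mathbb E[p(U)]\le10\bar I+\mathrm{OPT}/100$. Summing Lemma 4.4 over the bidders,
$$Y\le16\bar I+\mathrm{OPT}/100.$$

A bidder never buys more of an item than her standalone purchase. By Lemma 3.3, item $j$ is therefore sold with probability at most $n\eta=1/2$. Its availability to bidder $i$ is independent of her menu, type and budget.

Condition on her prices, her budget, $t_{ij}$ and her tariff for $j$. With probability at least $1/2$, no other offered item has a value that reaches its floor. If this happens and $j$ is available, she makes her standalone purchase of $j$. Summing over $i$ and $j$ gives $\mathrm{Rev}_{\rm item}\ge\bar I/4$. ∎

## 5 Two-Part Tariffs

For item prices $p$, let $\mathrm{TPT}(p)$ be the following instance of Algorithm 1. Bidder $i$ faces a fee menu with costs $c(S)=p(S)$. Her fee is drawn by the fee rule for $(p,A_i)$.

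Let $D(p)$ be the set of items sold in a simulated run of $\mathrm{TPT}(p)$. Dropping an item with $p_j>V_{\max}$ from a bundle strictly raises utility and lowers the price, so such items are never sold. Together with Lemma 3.1, this shows that $D$ is a demand simulator.

Set $\eta_1=1/4$ and $\eta_{k+1}=\eta_1\cdots\eta_k$. Then $\eta_2=1/4$, and $\eta_{k+1}=\eta_k^2$ for $k\ge2$. Let $K$ be the least index with $\eta_{K+1}\le1/(6m)$. We have
$$K=O(\log\log m),\qquad \eta_K>\frac1{6m},\qquad\sum_{k\ge2}\eta_k\le\frac13.$$

> **Algorithm 4: Item Prices and Entry Fees**
> 1. With probability $1/2$, run Algorithm 3 and stop.
> 2. Choose $k\in[K]$ uniformly at random. For XOS bidders, choose $k=1$.
> 3. Obtain $p$ from Algorithm 2 with $\eta=\eta_k$, and run $\mathrm{TPT}(p)$.

**Theorem 5.1.** Algorithm 4 is truthful and runs in polynomial time, including the computation of the bidders' choices. It is $O(\log\log m)$-approximate for subadditive bidders and $O(1)$-approximate for XOS bidders. Without budgets, it is a distribution over deterministic rationed posted-price mechanisms and two-part tariffs.

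Let $\mathrm{Rev}_k$ be the expected revenue of Step 3 for a given $k$, and let $p^k$ be its random prices. Let $Z_i^k$ be the variable $Z$ of bidder $i$ for these prices and the set available to her. Lemmas 3.2–3.5 give
$$\sum_i\mathbb E[\min\{B_i,Z_i^k\}]\le8000\,\mathrm{Rev}_k,\qquad \mathbb E[p^k(U)]\le\frac5{\eta_k}\mathrm{Rev}_k+\frac{\mathrm{OPT}}{100}.\tag{5}$$
Also, each item is sold with probability at most $\eta_k$.

**Lemma 5.2.** For subadditive bidders, $\ H/2\le8020\sum_{k=1}^K\mathrm{Rev}_k+\mathrm{OPT}/75$.

*Proof.* Fix a bidder, her type and her budget $b$. Run Step 3 independently for each $k\in[K]$, up to her arrival. Let $T_k$ be the set already sold in run $k$, and let $j_k$ attain the minimum that defines $Z^k$. Put
$$\Gamma_1=U,\qquad\Gamma_k=T_1\cap\dots\cap T_{k-1}.$$
Then $\Pr[j\in\Gamma_k]\le\theta_k$, where $\theta_1=1$ and $\theta_k=\eta_k$ for $k\ge2$. The set $\Gamma_k$ is independent of $(p^k,j_k)$.

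Call the runs *good* if $\Gamma_{K+1}=\emptyset$ and $j_k\notin\Gamma_k$ for all $2\le k\le K$. They fail to be good with probability at most $m\eta_{K+1}+\sum_{k\ge2}\eta_k\le1/2$.

If the runs are good, the sets $\Gamma_k\setminus T_k$ partition $U$. Moreover, the sets $\Gamma_k\setminus(T_k\cup\{j_k\})$ still cover $U\setminus\{j_1\}$. The $k$th of these sets is available in run $k$ and avoids $j_k$. By (1), subadditivity and (3),
$$h\le\sum_{k=1}^K\Big(Z^k+\sum_{j\in\Gamma_k}p^k_jx_j\Big).$$
Since $h\le b$, this remains true with each $Z^k$ replaced by $\min\{b,Z^k\}$.

The right side is nonnegative whether or not the runs are good. Taking expectations and summing over the bidders,
$$\frac H2\le\sum_{k=1}^K\Big(\sum_i\mathbb E[\min\{B_i,Z_i^k\}]+\theta_k\,\mathbb E[p^k(U)]\Big).$$
Now apply (5), using $\theta_k\le4\eta_k$ and $\sum_k\theta_k\le4/3$. ∎

**Lemma 5.3.** For XOS bidders, $\ H/4\le8020\,\mathrm{Rev}_1+\mathrm{OPT}/100$.

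*Proof.* Fix a bidder, type and budget with $h>0$. Let $j$ be the first index with $w([j])\ge h/2$. Put $U_1=[j]$ and $U_2=U\setminus[j]$. By (1) and subadditivity, $w(U_2)\ge h/2$ as well.

The minimum of an XOS function and a nonnegative constant is XOS [FLP19, Lemma 3.1]. So $\bar w=\min\{w,h/2\}$ is XOS. Each item lies in the available set $A$ with probability at least $3/4$. Using an additive function that attains $\bar w(U_\ell)$, we get
$$\mathbb E[\bar w(U_\ell\cap A)]\ge3h/8\qquad\text{for }\ell=1,2.$$
Both variables are at most $h/2$, so their minimum is at least their sum minus $h/2$. The minimum thus has expectation at least $h/4$.

One of $U_1,U_2$ avoids the item that defines $Z^1$. By (1) and (3), the minimum is at most $\min\{b,Z^1\}+\sum_jp_j^1x_j$. Take expectations, sum over the bidders and apply (5). ∎

*Proof of Theorem 5.1.* Substitute Theorem 4.1 and Lemma 5.2 into (2). The multiples of $\mathrm{OPT}$ on the right total less than $\mathrm{OPT}/10$. Therefore
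$$\mathrm{OPT}=O\Big(\mathrm{Rev}_{\rm item}+\sum_{k=1}^K\mathrm{Rev}_k\Big),$$
which is $O(K)$ times the revenue of Algorithm 4. For XOS bidders, Lemma 5.3 gives $\mathrm{OPT}=O(\mathrm{Rev}_{\rm item}+\mathrm{Rev}_1)$ in the same way. The remaining claims follow from Lemma 3.1, from Lemma 3.3 with $1/\eta_k<6m$, and from the form of the tariffs without budgets. ∎

## 6 Bundle Prices

We now remove the factor $\log\log m$.

**Theorem 6.1.** For subadditive bidders, with or without private budgets, one can compute in polynomial time an instance of Algorithm 1 with expected revenue $\Omega(\mathrm{OPT})$. The computation uses only value and demand queries. Every posted bundle price can be evaluated in polynomial time with value queries.

The mechanism runs Algorithm 3 or Algorithm 5 below, each with probability $1/2$. Algorithm 5 is built from three parts: requests of high liquid welfare, an online rule for serving them, and the continuation value of this rule.

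**Requests.** Given a bidder and item prices $p$, draw $(f,C)$ by the fee rule with $A=U$. For a qualified type $t$, let $S(t)$ be the answer to a demand query at $p$, and put
$$\pi(t)=v(t,S(t))\ge f+p(S(t)),\qquad\alpha(t)=\frac{g(f)}{\pi(t)}\le1.$$
For other types, put $S(t)=\emptyset$ and $\alpha(t)=0$.

The bidder's *request* $\tilde S$ is $S(t)$ with probability $\alpha(t)$, and is empty otherwise. For a qualified type, its expected value is exactly the liquid value $g(f)$.

Let $D(p)$ be the request of a uniformly random bidder with a fresh type. This is a demand simulator. For each bidder $i$ independently, obtain prices $p^{(i)}$ from Algorithm 2 with $\eta=1/(2n)$, and then draw $(f_i,C_i)$, $t_i$ and $\tilde S_i$. The requests are independent and can be sampled in polynomial time. By Lemma 3.3,
$$\sum_i\Pr[j\in\tilde S_i]\le\frac12\qquad\text{for every }j.\tag{6}$$
Their liquid welfare is
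$$\mathrm{LW}=\sum_i\mathbb E\big[g_i(f_i)\,\mathbf 1[t_i\text{ is qualified}]\big].$$

**Serving requests online.** We use the following form of the rounding in [CC23, MNP+26]. Appendix B contains a proof.

**Lemma 6.2.** Let $\tilde S_1,\dots,\tilde S_n$ be independent random sets that satisfy (6) and can be sampled in polynomial time. There is a distribution $\mathcal G$ on $\mathbb Z_{\ge0}^m$, which can be sampled in polynomial time, with the following property. Draw $G^0,\dots,G^n$ from $\mathcal G$, independently of each other and of the sets, and put
$$\Phi_i=\{j:G^i_j\ge G^0_j\},\qquad J_i=\Phi_i\setminus\bigcup_{k<i}(\tilde S_k\cap\Phi_k).$$
Then $\mathbb E[v(S\cap J_i)]\ge v(S)/6$ for every $i$, every fixed set $S$, and every fixed monotone subadditive $v$.

**Continuation values.** For a qualified type and $X\subseteq S_i(t)$, define
$$\psi_i(t,X)=\Big(\frac{v_i(t,X)}{\pi_i(t)}-\frac1{12}\Big)^+\in[0,1].$$
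For other types, let $\psi_i=0$.

Call $G^0$ together with all the triples $(p^{(i)},f_i,C_i)$ the *seed*. Conditioned on the seed, define
$$W_i(A)=\sum_{\ell\ge i}g_\ell(f_\ell)\ \mathbb E\Big[\psi_\ell\Big(t_\ell,\ \big(S_\ell(t_\ell)\cap\Phi_\ell\cap A\big)\setminus\bigcup_{i\le k<\ell}(\tilde S_k\cap\Phi_k)\Big)\Big].\tag{7}$$
In particular, $W_{n+1}=0$. Given the seed, the data of different bidders are independent. So, with $X=S_i(t_i)\cap\Phi_i\cap A$ and $\alpha=\alpha_i(t_i)$,
$$W_i(A)=\mathbb E\big[g_i(f_i)\psi_i(t_i,X)+\alpha W_{i+1}(A\setminus X)+(1-\alpha)W_{i+1}(A)\big].\tag{8}$$

We estimate (7) by sampling. Let $\omega_\ell=g_\ell(f_\ell)\Pr[C_\ell]$, which we know exactly. Since $\psi_\ell$ vanishes outside $C_\ell$, the $\ell$th term of (7) is $\omega_\ell$ times the mean of a $[0,1]$-valued variable in which $t_\ell$ is drawn conditioned on $C_\ell$.

For each pair $i\le\ell$, replace this mean by an average over $N'$ independent samples, using the same samples for all $A$. Call the result $\widehat W_i(A)$. It is monotone in $A$ and can be evaluated with $O(nN')$ value queries.

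Let $\varepsilon=10^{-8}/n^2$ and $N'=\lceil\varepsilon^{-2}\ln(2n^22^m)\rceil$. There are at most $n^22^m$ averages. By the maximal inequality that follows from Hoeffding's lemma, their largest error has expectation at most $\sqrt{\ln(2n^22^m)/(2N')}\le\varepsilon$. Thus $\Delta=\max_{i,A}|\widehat W_i(A)-W_i(A)|$ satisfies
$$\mathbb E[\Delta]\le\varepsilon\sum_\ell\mathbb E[\omega_\ell]\le2n\varepsilon\,\mathrm{OPT},\tag{9}$$
where the last step is Lemma 3.5.

> **Algorithm 5: Bundle Mechanism**
> 1. Draw the seed and the samples that define $\widehat W_1,\dots,\widehat W_n$. Set $\widehat W_{n+1}=0$.
> 2. Run Algorithm 1. Bidder $i$, with available set $A$, faces the fee menu with fee $f_i/12$ and costs
> $$c(S)=\widehat W_{i+1}(A)-\widehat W_{i+1}(A\setminus S).$$

The costs are nonnegative by monotonicity. Step 1 takes polynomial time and uses no real bidder's report. Let $\mathrm{Rev}_{\rm bun}$ be the expected revenue of Algorithm 5.

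**Lemma 6.3.** $H\le8010\,\mathrm{LW}+\mathrm{OPT}/100$.

*Proof.* Let $p$ have the common distribution of the $p^{(i)}$, and define $Z_i$ for $p$ and $A=U$. By (1) and (3),
$$h_i\le\min\{B_i,Z_i\}+\sum_jp_jx_{ij}.$$
Lemmas 3.4 and 3.5 then give $H\le8000\,\mathrm{LW}+\mathbb E[p(U)]$.

For a qualified type, $\alpha(t)\,p(S(t))\le g(f)$. Hence $\mathbb E[p(D)]\le\mathrm{LW}/n$, and Lemma 3.3 gives $\mathbb E[p(U)]\le10\,\mathrm{LW}+\mathrm{OPT}/100$. ∎

**Lemma 6.4.** $\mathrm{LW}\le156\,\mathrm{Rev}_{\rm bun}+72n^2\varepsilon\,\mathrm{OPT}$.

*Proof.* First average (7) over the seed, with $i=1$ and $A=U$. The set in the $\ell$th term is $S_\ell(t_\ell)\cap J_\ell$, and $J_\ell$ is independent of $(p^{(\ell)},f_\ell,C_\ell,t_\ell)$. By Lemma 6.2, a qualified type has $\mathbb E[\psi_\ell]\ge1/6-1/12$. Therefore
$$\mathbb E[W_1(U)]\ge\mathrm{LW}/12.\tag{10}$$

Now fix the seed and the samples. Let $r_i(A)$ be the expected payment of the real bidder $i$ when $A$ is available. Replacing $W$ by $\widehat W$ on both sides of (8) gives
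$$\widehat W_i(A)-\widehat W_{i+1}(A)\le\mathbb E\big[g_i(f_i)\psi_i(t_i,X)-\alpha\,c(X)\big]+2\Delta.$$

The expression inside the expectation is zero for an unqualified type. For a qualified type it is at most $g_i(f_i)$, and it equals
$$\alpha\Big[\Big(v_i(t_i,X)-\frac{\pi_i(t_i)}{12}\Big)^+-c(X)\Big].$$
Since $\pi_i(t_i)\ge f_i$, it can be positive only if
$$v_i(t_i,X)>f_i/12+c(X).\tag{11}$$

When (11) holds, $X$ is a nonempty available bundle worth more than its price. By Lemma 3.2, a real bidder of this type pays at least $\min\{B_i,f_i/12\}$. Her budget is independent of her type, and $g_i(f_i/12)\ge g_i(f_i)/12$. It follows that
$$\widehat W_i(A)-\widehat W_{i+1}(A)\le12\,r_i(A)+2\Delta.$$

Her payment also covers the cost of the bundle she actually takes, again by Lemma 3.2. So
$$\mathbb E\big[\widehat W_{i+1}(A_i)-\widehat W_{i+1}(A_{i+1})\ \big|\ A_i\big]\le r_i(A_i).$$

Add the last two inequalities along the real run and sum over $i$. The left side telescopes to $\widehat W_1(U)$, which is at least $W_1(U)-\Delta$. Averaging over the seed and the samples,
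$$\mathbb E[W_1(U)]\le13\,\mathrm{Rev}_{\rm bun}+3n\,\mathbb E[\Delta].$$
Combining this with (9) and (10) proves the lemma. ∎

*Proof of Theorem 6.1.* Since $8010\cdot72\cdot10^{-8}<1/100$, Lemmas 6.3 and 6.4 give
$$H\le8010\cdot156\,\mathrm{Rev}_{\rm bun}+\mathrm{OPT}/50.$$
With (2) and Theorem 4.1,
$$\frac{19}{20}\,\mathrm{OPT}\le64\,\mathrm{Rev}_{\rm item}+2\cdot8010\cdot156\,\mathrm{Rev}_{\rm bun}.$$
Hence the even mixture of Algorithms 3 and 5 earns $\Omega(\mathrm{OPT})$. The claims about running time were verified during the construction. ∎

**Remark 6.5 (Bidders need not optimize exactly).** In Algorithm 5, let the seller draw a fresh $\Phi_i$ and announce it together with $p^{(i)}$. Bidder $i$ can then compute the bundle $X$ with one demand query.

The proof of Lemma 6.4 uses only one fact about her behavior: she spends at least $\min\{B_i,f_i/12\}$ whenever (11) holds. She may therefore pick any affordable lottery by any heuristic. If (11) holds, she then moves mass from $\emptyset$ to $X$ until that mass or her money runs out, which can only raise her utility. The same revenue bound follows. This is in the spirit of implementation in advised strategies [CTW20].

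## 7 Conclusion

Treating entry fees as budgets reduces the multi-item part of revenue maximization to a liquid welfare problem, which can be solved without regard to incentives. This gives a polynomial-time algorithm for subadditive bidders, as asked in [COZ22], and it accommodates real budgets as well.

Our two theorems leave a natural gap. We do not know whether a constant ratio is possible for subadditive bidders if their exact best responses must also be computed with polynomially many demand queries. It would also be useful to bring the constants down to a practical range.

## References

- [BHK+24] K. Banihashem, M. Hajiaghayi, D. Kowalski, P. Krysta, J. Olkowski. Power of posted-price mechanisms for prophet inequalities. SODA 2024.
- [BGGM10] S. Bhattacharya, G. Goel, S. Gollapudi, K. Munagala. Budget constrained auctions with heterogeneous items. STOC 2010.
- [BILW14] M. Babaioff, N. Immorlica, B. Lucier, S. M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. FOCS 2014.
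- [CC23] J. Correa, A. Cristi. A constant factor prophet inequality for online combinatorial auctions. STOC 2023.
- [CCW23] Y. Cai, Z. Chen, J. Wu. Simultaneous auctions are approximately revenue-optimal for subadditive bidders. FOCS 2023.
- [CD17] Y. Cai, C. Daskalakis. Learning multi-item auctions with (or without) samples. FOCS 2017.
- [CDW16] Y. Cai, N. Devanur, S. M. Weinberg. A duality based unified approach to Bayesian mechanism design. STOC 2016.
- [CG00] Y.-K. Che, I. Gale. The optimal mechanism for selling to a budget-constrained buyer. Journal of Economic Theory, 2000.
- [CGMW18] Y. Cheng, N. Gravin, K. Munagala, K. Wang. A simple mechanism for a budget-constrained buyer. WINE 2018. arXiv:1809.05207.
- [CHMS10] S. Chawla, J. Hartline, D. Malec, B. Sivan. Multi-parameter mechanism design and sequential posted pricing. STOC 2010.
- [CM16] S. Chawla, J. B. Miller. Mechanism design for subadditive agents via an ex ante relaxation. EC 2016.
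- [COZ22] Y. Cai, A. Oikonomou, M. Zhao. Computing simple mechanisms: Lift-and-round over marginal reduced forms. STOC 2022. arXiv:2111.03962.
- [CTW20] L. Cai, C. Thomas, S. M. Weinberg. Implementation in advised strategies: Welfare guarantees from posted-price mechanisms when demand queries are NP-hard. ITCS 2020.
- [CZ17] Y. Cai, M. Zhao. Simple mechanisms for subadditive buyers via duality. STOC 2017.
- [DDW15] C. Daskalakis, N. Devanur, S. M. Weinberg. Revenue maximization and ex-post budget constraints. EC 2015.
- [DKL20] P. Dütting, T. Kesselheim, B. Lucier. An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions. FOCS 2020.
- [DPL14] S. Dobzinski, R. Paes Leme. Efficiency guarantees in auctions with budgets. ICALP 2014.
- [Eff26] An efficient 1/4-competitive prophet inequality for subadditive combinatorial allocations. arXiv:2612.11643, 2026.
- [FLP19] D. Fotakis, K. Lotidis, C. Podimata. A bridge between liquid and social welfare in combinatorial auctions with submodular bidders. AAAI 2019.
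- [GK16] K. Goldner, A. Karlin. A prior-independent revenue-maximizing auction for multiple additive bidders. WINE 2016.
- [HJ74] J. Hoffmann-Jørgensen. Sums of independent Banach space valued random variables. Studia Mathematica, 1974.
- [KV12] P. Krysta, B. Vöcking. Online mechanism design (randomized rounding on the fly). ICALP 2012.
- [MNP+26] C. MacRury, R. Neogi, K. Pashkovich, S. Singla, S. M. Sundaram, C. Swamy. Efficient algorithms for online subadditive combinatorial allocations. arXiv:2610.09050, 2026.
- [RW15] A. Rubinstein, S. M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. EC 2015.
- [Yao15] A. C.-C. Yao. An $n$-to-1 bidder reduction for multi-item auctions and its applications. SODA 2015.

# Appendix

## A Supplementary Material for Section 3

*Proof of Lemma 3.1.* A bidder cannot affect her own menu, and she takes her best affordable option from it. The empty bundle is always an option. This proves the claims about incentives and budgets.

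For an item menu, compute each standalone purchase by buying the cheapest units first, and then compare the items.

For a fee menu with costs $p(S)$, write $P(S)=f+p(S)$. Consider the following program, with a variable $a_S\ge0$ for each nonempty $S\subseteq A$:
$$\max\sum_Sa_S\big(v(S)-(1-\xi)P(S)\big)\quad\text{subject to}\quad\sum_Sa_S\le1,\quad\sum_Sa_SP(S)\le B.$$
Its vertices have at most two nonzero coordinates, each of polynomial bit length. So for a sufficiently small $\xi>0$ of polynomial bit length, an optimal vertex maximizes utility first and payment second.

The dual has two variables $\nu,\kappa\ge0$, and its constraints are
$$v(S)-(1-\xi+\kappa)\,p(S)\le\nu+(1-\xi+\kappa)f.$$
One demand query and one value query separate these constraints, if the items outside $A$ are priced above $V_{\max}$. The ellipsoid method therefore solves both programs in polynomial time.

Without budgets, every utility-maximizing bundle of a fee menu is affordable, since its price is at most its value. The most expensive such bundle is then a valid choice. ∎

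## B Supplementary Material for Section 6

*Proof of Lemma 6.2.* The construction is the recursive height of [MNP+26], and the symmetry argument goes back to [CC23].

Take an infinite rooted tree in which each node has $n$ children. Label the edge to each $i$th child with an independent copy of $\tilde S_i$. Let $G_j$ be the length of the longest path from the root whose labels all contain $j$.

By (6), the expected number of such paths of length $d$ is at most $2^{-d}$. So $G_j$ is almost surely finite. Let $\mathcal G$ be the law of $(G_j)_{j\in U}$. To sample it, expand only the nodes whose path labels share an item. The expected number of these nodes is at most $2m$.

Splitting at the root shows that the vector with coordinates
$$\max_{k\in[n]}\ \mathbf 1[j\in\tilde S_k]\,(1+G_j^k)$$
also has law $\mathcal G$. Fix $i$, and form such a vector $G^*$ from the actual pairs $(\tilde S_k,G^k)$ for $k<i$ and from fresh pairs for $k\ge i$. Then $G^*$, $G^0$ and $G^i$ are independent and identically distributed.

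If $j\in\tilde S_k\cap\Phi_k$ for some $k<i$, then $G_j^*\ge1+G_j^k>G_j^0$. Hence
$$J_i\supseteq\{j:\ G_j^*\le G_j^0\le G_j^i\}.$$
Permuting the three vectors gives six identically distributed sets, and together they cover $U$. Monotonicity and subadditivity now give $6\,\mathbb E[v(S\cap J_i)]\ge v(S)$. ∎
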